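\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\scB}{\mathscr{B}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\scK}{\mathscr{K}}
\newcommand{\scP}{\mathscr{P}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\scU}{\mathscr{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gE}{g_{\mathrm{Euc}}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
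\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Index}{\operatorname{Index}}

\title[Generic regularity in every dimension for strict blow-ups]{Generic regularity of minimal hypersurfaces with strictly minimizing blow-ups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a generic smooth metric on a closed manifold of any dimension, a locally stable minimal hypersurface is smooth if its blow-ups are uniformly strictly minimizing and its tangent cones are unique up to rotation. Nothing is assumed about the Morse index, the size of the singular set or the regularity of the links. A singularity of this kind whose tangent cone splits off $\RR^k$ has codimension at least $1+k(k+1)/2$ in the space of metrics. This reduces the generic regularity conjecture to the two hypotheses, but does not settle it. The proof compares two hypersurfaces with a common singular point, using a non-concentration estimate that needs no description of the singular set.
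\end{abstract}
\maketitle

\section{Introduction}

A stable minimal hypersurface in an $(n+1)$-manifold, with a singular set of vanishing $\cH^{n-2}$-measure, is smooth outside a set of dimension at most $n-7$ \cite{SS}. Little more can be said for an arbitrary smooth metric. L. Simon \cite{Si23} realized any closed subset of $\RR^k$ as a singular set, and Z. Liu \cite{Liu26b} showed that these examples minimize area. Minimizing cones may themselves have singular links \cite{Cui}. One therefore hopes that a generic metric behaves better.\\

\noindent\textbf{Q 1}: \textit{For a generic metric on a closed manifold, is every locally stable minimal hypersurface smooth?}\\

Y. Li and Z. Wang \cite{LW20} conjectured that the answer is yes. For area minimizers the conjecture is much older; see \cite{Liu26a}, where it is shown to fail for mod $2$ minimizers of higher codimension.

In dimension $8$, minimizers were treated by Hardt--Simon \cite{HS} and N. Smale \cite{Sm}. The generic existence of one smooth minimal hypersurface is due to Chodosh--Liokumovich--Spolaor \cite{CLS} under positive Ricci curvature and to Li--Wang \cite{LW20} in general. Building on \cite{Wa}, Li--Wang \cite{LW25} later answered Q 1 in this dimension. In higher dimensions, Carlotto--Li--Wang \cite{CLW} excluded hypersurfaces whose singular points are all isolated with regular tangent cones; see also \cite{CLW2,Che}. Non-isolated singularities have been removed for minimizers in dimensions $9$ and $10$ by Chodosh--Mantoulidis--Schulze \cite{CMS}, and in dimension $11$ by Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW}.

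Two difficulties appear beyond dimension $11$. The first, pointed out in \cite{CMSW}, is that tangent cones might be degenerate, for instance not strictly stable or not strictly minimizing. The second is present even for the Simons cone. The method of \cite{CMS,CMSW} moves the hypersurface in a monotone one-parameter family. It succeeds at a tangent cone $\bC_0\times\RR^k$ only if $k$ is small compared with the rate at which the leaves separate, and for the Simons cone this means $k\le3$.\\

\noindent\textbf{Q 2}: \textit{Can a singularity persist merely because its spine is large?}\\

We show that it cannot, once degenerate blow-ups and non-unique tangent cones are set aside. For a minimal hypersurface $\Sigma$ and $y\in\overline\Sigma$, let $r_\Sigma(y)$ be the supremum of the radii $r$ for which $\overline\Sigma\cap B_r(y)$ is smooth and satisfies $|A|\le1/r$. It is $0$ at singular points. In the ambient space put
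\[
 d(z)=\dist(z,\overline\Sigma),\qquad
 \varrho(z)=\inf_{y\in\overline\Sigma}\big(\dist(z,y)+r_\Sigma(y)\big).
\]

\begin{Def}\label{def:strict}
Let $\kappa>0$. The boundary $N$ of a perimeter minimizing set $E\subset\RR^{n+1}$ is \textbf{$\kappa$-strict} if
\begin{equation}\label{eq:strict}
 P(F;B_R)-P(E;B_R)\ \ge\ \kappa\int_{F\Delta E}\frac{d}{\varrho^2}
 \qquad\text{whenever } F\Delta E\Subset B_R .
\end{equation}
For a hyperplane, $\varrho=\infty$ and the right side is zero.

A \textbf{blow-up} of $\Sigma\subset(M,g)$ is a varifold limit of $r_j^{-1}\exp_{x_j}^{-1}(\Sigma)$, where $x_j\in\overline\Sigma$ and $r_j\to0$. The centers are allowed to move. We say that $\Sigma$ \textbf{has strict blow-ups} if, for some $\kappa>0$, every blow-up is a $\kappa$-strict boundary with multiplicity one.
\end{Def}

Inequalities of the form \eqref{eq:strict} go back to De Philippis--Maggi \cite{DM}. For a cone with a smooth link, $\varrho$ is comparable to $|z|$. A theorem of G. Niu \cite[Theorem~3]{Niu} then says that \eqref{eq:strict} holds for some $\kappa$ exactly when the cone is strictly stable and strictly minimizing in the sense of \cite{HS}.

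\begin{Thm}[Main Theorem]\label{thm:main}
Let $M$ be a closed manifold of dimension $n+1\ge8$. For a $C^\infty$-generic metric on $M$, a minimal hypersurface with strict blow-ups has no singular point at which the tangent cone is unique up to rotation. In particular, every minimal hypersurface with strict blow-ups and unique tangent cones is smooth.
\end{Thm}

Here is a class in which both hypotheses can be checked. Fix finitely many regular cones $\bC_i$ that are strictly stable and strictly minimizing, for example minimizing quadratic cones. Say that $\Sigma$ is \textbf{of Hardt--Simon type} if, for some such list, each of its blow-ups has multiplicity one and is congruent to a hyperplane, to some $\bC_i\times\RR^k$, or to $S\times\RR^k$ with $S$ a leaf of the Hardt--Simon foliation of some $\bC_i$. These are the pieces on which the construction in \cite{Si23} is modelled.

\begin{Cor}\label{cor:HS}
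In every dimension, for a generic metric, every minimal hypersurface of Hardt--Simon type is smooth.
\end{Cor}

The proof also bounds the codimension of each singularity. We write $\Index(\Gamma)$ for the Morse index of the link $\Gamma=\bC\cap S^n$ of a cone $\bC$, as a minimal hypersurface of $S^n$.

\begin{Thm}\label{thm:families}
For a generic smooth family of metrics $\{g_a\}_{a\in[0,1]^\ell}$ on $M$ the following holds. Let $\Sigma\subset(M,g_a)$ be a minimal hypersurface with strict blow-ups, and suppose that at $x\in\Sing(\Sigma)$ its tangent cone $\bC$ is unique up to rotation. If $\bC$ has link $\Gamma$ and a spine of dimension $k$, then
\[
 n+2+\frac{k(k+1)}2\ \le\ \Index(\Gamma)\ \le\ n+1+\ell .
\]
\end{Thm}

Theorem \ref{thm:main} is the case $\ell=0$. Along a generic path of metrics such a cone has trivial spine, and a large spine makes a singularity rarer.

\begin{Rem}
These results do not answer Q 1. A smooth hypersurface satisfies both hypotheses, so Theorem \ref{thm:main} shows that Q 1 is equivalent to the hypotheses being generic, and we cannot prove that they are. Nor do we show that a singular $\Sigma$ with strict blow-ups can be perturbed to a smooth one, because a perturbation might create blow-ups that are not strict. The theorems of \cite{LW25,CLW,CMS,CMSW} need no strictness and are not contained in ours. What is new is that the dimension, the spine, the links and the structure of the singular set are all unrestricted.
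\end{Rem}

\subsection{Some conventions}
The manifold $M$ is closed and connected. As in \cite{LW20}, a \emph{minimal hypersurface} is a smooth embedded hypersurface $\Sigma$ of finite area and zero mean curvature that is stable near each point of $\overline\Sigma$ and has $\cH^{n-2}(\overline\Sigma\setminus\Sigma)=0$. We identify $\Sigma$ with the regular part of its closure and write $\Sing(\Sigma)=\overline\Sigma\setminus\Sigma$. It may be disconnected or one-sided. In the one-sided case, functions on $\Sigma$ are to be read as normal sections. The Jacobi operator is $L$, and $Q(u,v)=-\int uLv$ is the second variation form. \emph{Generic} means residual in the $C^\infty$ topology.

\subsection{Sketch of Proof}
Covering the singular hypersurfaces by countably many pieces and counting dimensions in each is the scheme of \cite{LW25,CLW}, which extends B. White's structure theorem \cite{Wh}. The comparison of the index of the link with $n+1$ also appears there. Those works rely on the singular points being isolated. We replace this by three steps.\\

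\paragraph{\textbf{Step 1}}
We show that the difference of two nearby hypersurfaces does not concentrate at the singular set. Estimates of this kind were introduced by Simon \cite{Si93}, and used in \cite{Sz,CMSW}, near cylindrical cones. Ours compares two arbitrary hypersurfaces. Strictness gives a Cheeger-type inequality for their difference, in the conformal metric $\varrho^{-2}g$. This inequality can be localized to cells of bounded size, and on each cell it follows from the blow-ups by compactness.\\

\paragraph{\textbf{Step 2}}
Suppose that two hypersurfaces share a singular point and stay close to cones at all small scales. If their difference were dominated at one scale by Jacobi fields of degree less than $1$, a three-ball argument as in \cite{Si85} would make it grow without bound. So a common singular point imposes $\Index(\Gamma)\ge n+2$ conditions.\\

\paragraph{\textbf{Step 3}}
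A Runge-type argument shows that all these modes can be excited by changing the metric away from the singular set. The position of the singular point provides only $n+1$ parameters. Hence the bad metrics in a suitable finite-dimensional family form a Lipschitz image of a set of smaller dimension.

\section{Preliminaries}

\subsection{Convergence}\label{sub:conv}
The function $r_\Sigma$ is $1$-Lipschitz. Hence $\varrho$ is $1$-Lipschitz and agrees with $r_\Sigma$ on $\overline\Sigma$. Moreover
\[
 d\le\varrho\le\dist(\cdot,\Sing(\Sigma)),\qquad \{\varrho=0\}=\Sing(\Sigma),\qquad |A|\le\varrho^{-1}\ \text{ on }\Sigma .
\]
In a coordinate ball, $\overline\Sigma$ is the boundary of a set $E$ of finite perimeter, which is unique up to taking the complement.

We use the compactness theorem of Schoen--Simon \cite{SS}. If $g_j\to g$ in $C^4$ and the $\Sigma_j$ are stable with bounded area in a ball, then a subsequence converges as varifolds to a minimal hypersurface $\Sigma$ with integer multiplicities, and $\dim\Sing(\Sigma)\le n-7$. Suppose that the multiplicity is one. Then by Allard's theorem the convergence is graphical and $C^3$ on compact subsets of $\Sigma$. Consequently the sets $E_j$, suitably chosen, converge in $L^1_{\rm loc}$, and the functions $d_j,\varrho_j$ converge locally uniformly (compare \cite[Lemma~2.4]{CMS}). We refer to \cite{Ma} for compactness, density estimates and $\eps$-regularity of perimeter minimizers.

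Let $\scK_\kappa$ be the set of $\kappa$-strict boundaries through the origin. It is invariant under rotations and dilations, and it is compact. Indeed, let $E_j\to E$ and let $F$ be a competitor for $E$. Glue $F$ to $E_j$ along a sphere on which $E_j\to E$ in $L^1$, and apply Fatou's lemma in \eqref{eq:strict}.

For an open set $U$, let $\scB(\Sigma\cap U)$ be the space of $u\in W^{1,2}_{\rm loc}(\Sigma\cap U)$ with
\[
 \|u\|^2:=\int_{\Sigma\cap U}|\nabla u|^2+\frac{u^2}{\varrho^2}<\infty .
\]
Let $\zeta_\eta$ be a function of $\varrho$ that vanishes on $\{\varrho\le\eta\}$, equals $1$ on $\{\varrho\ge2\eta\}$ and has $|\nabla\zeta_\eta|\le1/\eta$. Then $\zeta_\eta u\to u$ in $\scB$ as $\eta\to0$. So an element of $\scB$ with compact support in $U$ is a limit of functions in $C_c^\infty(\Sigma\cap U)$, and may be used as a test function. Also $\int_{\{\varrho\le\eta\}}u^2\le\eta^2\|u\|^2$, so for compact $\overline\Sigma$ the embedding $\scB(\Sigma)\subset L^2(\Sigma)$ is compact.

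Applying \eqref{eq:strict} to the normal graph of $t\varphi$ and letting $t\to0$ gives, for $N\in\scK_\kappa$ and $\varphi\in C^1_c(N)$,
\begin{equation}\label{eq:hardy}
 Q(\varphi,\varphi)\ge\kappa\int_N\frac{\varphi^2}{\varrho^2},
 \qquad\text{and hence}\qquad
 Q(\varphi,\varphi)\ge\kappa_1\|\varphi\|^2,\quad \kappa_1:=\frac{\kappa}{\kappa+2}.
\end{equation}
Since $\cH^{n-2}(\Sing N)=0$, there are cut-off functions that vanish near $\Sing N$, tend to $1$ on $N$ and have Dirichlet energy tending to $0$ locally. Inserting them shows that $\varrho^{-2}$ is locally integrable on $\overline N$.

\subsection{Examples of Strict Boundaries}

\begin{Prop}\label{prop:examples}
Let $\bC\subset\RR^{m+1}$ be a non-flat regular cone that is strictly stable and strictly minimizing. There is $\kappa>0$ such that $\bC\times\RR^k$ and $S\times\RR^k$ are $\kappa$-strict for every $k\ge0$ and every Hardt--Simon leaf $S$ of $\bC$.
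\end{Prop}

\begin{proof}
Slicing in the $\RR^k$ factor reduces the claim to $k=0$. The case of $\bC$ is Niu's theorem quoted above. For the leaves we adapt the flux argument of \cite{DM,Niu}.

By \cite[Theorems~2.1 and~3.2]{HS}, the two sides of $\bC$ are foliated by the dilates of smooth minimizing hypersurfaces $S_\pm$ asymptotic to $\bC$. On $S_\pm$ the function $|z\cdot\nu|$ is comparable to $|z|^{-\alpha}$, for some $0<\alpha<(m-2)/2$. Set $T=\pm\lambda^{1+\alpha}$ on $\lambda S_\pm$ and $T=0$ on $\bC$. Then $|\nabla T|$ is comparable to $|z|^\alpha$ off $\bC$. The field $X=\nabla T/|\nabla T|$ extends continuously to $\RR^{m+1}\setminus\{0\}$ and is divergence free.

By scaling and symmetry it is enough to treat $E=\{T<1\}$. For a competitor $F$ the perimeter deficit is
\[
 \delta=\tfrac12\int_{\partial^*F}|\nu_F-X|^2 .
\]
Put $\langle z\rangle=(1+|z|^2)^{1/2}$ and $b=(T-1)\langle z\rangle^{-1-\alpha}$. Then $|b|\le C$, $|\nabla b|\le C/\langle z\rangle$ and $\varrho\ge c\langle z\rangle$. The lower bound for $|\nabla T|$ gives $d\le C|b|\langle z\rangle$. So it suffices to bound $I=\int_{F\Delta E}|b|/\langle z\rangle$ by $C\delta$.

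Off $\bC$, let $Y=|\nabla T|\,|z|^{-\alpha}\langle z\rangle^{-2-\alpha}z^\top$, where $z^\top$ is the part of $z$ tangent to the leaf. For a field $Z$ tangent to the leaves, $\Div(|\nabla T|Z)=|\nabla T|\Div_{\rm leaf}Z$. The leaves are minimal, so
\[
 \Div Y\ge(m-2-2\alpha)|\nabla T|\,|z|^{-\alpha}\langle z\rangle^{-2-\alpha}\ge c\langle z\rangle^{-2-\alpha},
 \qquad |Y|\le C\langle z\rangle^{-1-\alpha}.
\]
Apply the divergence theorem to $(T-1)Y$ in $\{|T|>t\}$ and let $t\to0$. No flux crosses a leaf, and therefore
\[
 cI\le\int_{\partial^*F\setminus\bC}(T-1)Y\cdot(\nu_F-X)\le C\delta^{1/2}\Big(\int_{\partial^*F}b^2\Big)^{1/2}.
\]
Finally $1=X\cdot\nu_F+\frac12|\nu_F-X|^2$, and $b=0$ on $\partial E$. The divergence theorem for $b^2X$ thus gives $\int_{\partial^*F}b^2\le C\delta+CI$. Hence $I\le C\delta$.
\end{proof}

\subsection{Jacobi Fields on Strict Cones}
Let $\bC\in\scK_\kappa$ be a non-flat cone with link $\Gamma$, which may be singular. Then $\varrho$ is homogeneous of degree one and $\varrho\le|z|$. Let $Q_\Gamma(\psi)=\int_\Gamma|\nabla\psi|^2-|A|^2\psi^2$. Use test functions $a(|z|)\psi(z/|z|)$ in \eqref{eq:hardy} and optimize in $a$. This gives
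\[
 Q_\Gamma(\psi)+\Big(\frac{n-2}2\Big)^2\int_\Gamma\psi^2\ \ge\ \kappa\int_\Gamma\frac{\psi^2}{\varrho^2}.
\]
So $Q_\Gamma$ is a closed semibounded form on $\scB(\Gamma)$, which embeds compactly in $L^2(\Gamma)$. It has an orthonormal basis of eigenfunctions $\psi_j$, with eigenvalues
\[
 -\Big(\frac{n-2}2\Big)^2<\sigma_1\le\sigma_2\le\dots\to\infty .
\]
The \textbf{roots} of $\bC$ are the numbers $\gamma_j>-\frac{n-2}2$ with $\gamma_j(\gamma_j+n-2)=\sigma_j$, counted with multiplicity. Each $|z|^{\gamma_j}\psi_j$ is a Jacobi field in $\scB(\bC\cap B_R)$ for every $R$. Since $\gamma_j<1$ if and only if $\sigma_j<n-1$, we have $\Index(\Gamma)=\#\{j:\gamma_j<1\}$.

\begin{Lem}\label{lem:cone}
\begin{enumerate}[(i)]
\item A Jacobi field $u$ that lies in $\scB(\bC\cap B_r)$ for every $r<1$ has an expansion $u=\sum_jc_j|z|^{\gamma_j}\psi_j$ in $B_1$.
\item At least $n+2$ roots are $\le0$. If the spine of $\bC$ has dimension $k$, at least $n+2+k(k+1)/2$ roots are $<1$.
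\end{enumerate}
\end{Lem}

\begin{proof}
(i) Test the equation with $a(|z|)\psi_j$. The $j$-th coefficient of $u$ is then a combination of $r^{\gamma_j}$ and $r^{2-n-\gamma_j}$. The second power is excluded because $\int u^2|z|^{-2}\le\int u^2\varrho^{-2}<\infty$ near the origin.

(ii) Write $\bC=\bC_0\times\RR^k$ with coordinates $(x,y)$, where $\bC_0\subset\RR^{m+1}$ has trivial spine and $m=n-k$. The cone $\bC_0$ inherits \eqref{eq:hardy}, by using test functions that vary slowly in $y$. So the discussion above applies to it. Let $\phi$ be its Jacobi field of lowest root $-\alpha$.

J. Zhu \cite{Zhu} extended Simons' eigenvalue estimate to singular links: the first eigenvalue of $-\Delta-|A|^2$ on the link of the non-flat minimizing cone $\bC_0$ is at most $-(m-1)$. Thus $\alpha(m-2-\alpha)\ge m-1$, and $\alpha>1$.

For a homogeneous polynomial $P(y)$ of degree at most two, the function
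\[
 \Big(P(y)-\frac{\Delta P}{2(m-2\alpha)}\,|x|^2\Big)\phi(x)
\]
is a Jacobi field on $\bC$ of degree $\deg P-\alpha$. This degree is less than $1$, and it is negative if $\deg P\le1$. The translations $\nu\cdot e$, $e\in\RR^{m+1}$, give $m+1$ further independent Jacobi fields of degree $0$. All these fields lie in $\scB(\bC\cap B_1)$. By (i) there are at least $(m+1)+(1+k)=n+2$ roots $\le0$, and $k(k+1)/2$ more roots $<1$.
\end{proof}

\subsection{Controlled Hypersurfaces}
Let $\scK$ be a compact subset of $\scK_\kappa$. We say that $\Sigma$ is \textbf{$\eps$-close to $\scK$ at $(y,r)$} if there are normal coordinates on $B_{r/\eps}(y)$ in which, after dilation by $1/r$:
\begin{itemize}
\item $\|g-\gE\|_{C^4(B_{1/\eps})}\le\eps$, and $\Sigma$ is stable in $B_{1/\eps}$;
\item for some $N\in\scK$, we have $|\int_\Sigma\varphi-\int_N\varphi|\le\eps$ for all $1$-Lipschitz $\varphi$ with $|\varphi|\le1$ and support in $B_{1/\eps}$.
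\end{itemize}
We call $\Sigma$ \textbf{$\eps$-controlled below scale $\lambda$} if it is $\eps$-close to $\scK_\kappa$ at $(y,r)$ for all $y\in\overline\Sigma$ and $r\le\lambda$. If the blow-ups of $\Sigma$ are $\kappa$-strict, then for every $\eps$ it is $\eps$-controlled below some scale.

These conditions are intrinsic and closed under convergence. We always take $\eps$ so small that no plane of multiplicity at least two is $\eps$-close to $\scK_\kappa$. Then the following holds by \S\ref{sub:conv}.
\begin{equation}\label{eq:proper}
\parbox{0.85\textwidth}{If $g_j\to g$ and each $\Sigma_j\subset(M,g_j)$ is $\eps$-controlled below scale $\lambda$, then a subsequence converges with multiplicity one to a minimal hypersurface of $(M,g)$ that is $\eps$-controlled below scale $\lambda$.}
\end{equation}

\section{Non-concentration of Differences}\label{sec:noncon}

Throughout this section $\kappa$ is fixed, and constants depend only on $n$ and $\kappa$ unless stated otherwise. Given two sets $E,E'$, let
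\[
 \mu=\mathbf 1_{E\Delta E'}\,\frac{d}{\varrho^2}\,dz ,
\]
where $d$ and $\varrho$ are those of $\partial E$. For a function $\omega$, let $\omega^\sharp(z)$ be its oscillation on $B(z,\varrho(z)/2)$.

\subsection{A Cheeger Inequality in $\RR^{n+1}$}

\begin{Lem}\label{lem:cheeger}
Let $N=\partial E$ be non-flat and $\kappa$-strict, and let $E'$ minimize perimeter in $\RR^{n+1}$. We allow $\partial E'=\emptyset$. Then every continuous $\omega\ge0$ with compact support in $\{\varrho>0\}$ satisfies
\[
 \int\omega\,d\mu\le C_0\int\omega^\sharp\,d\mu .
\]
The same holds for $\mu=u^2\varrho^{-2}\cH^n\llcorner N$ if $u$ is a Jacobi field near $\supp\omega\cup\supp\omega^\sharp$.
\end{Lem}

\begin{proof}
For $t>0$ let $A=\{\omega>t\}$. Let $S$ be the set of $z$ for which $B(z,\varrho(z)/2)$ meets both $A$ and its complement. It suffices to prove $\mu(A)\le C_0\mu(S)$ and integrate in $t$.

Fix a small $c=c(n)$. Write $B_z=B(z,c\varrho(z))$, and let $aB_z$ be the concentric ball with $a$ times the radius. Define
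\[
 \chi=\Big(1-\frac{\dist(\cdot,A)}{c\varrho}\Big)_+,\qquad
 Y=\overline{\{0<\chi<1\}},\qquad Y'=\{z:2B_z\cap Y\ne\emptyset\}.
\]
Then $\chi$ has compact support in $\{\varrho>0\}$, $|\nabla\chi|\le C/\varrho$, and $200B_z\subset S$ for $z\in Y'$. For a Jacobi field, \eqref{eq:hardy} gives
\[
 \kappa\mu(A)\le Q(\chi u,\chi u)=\int_Nu^2|\nabla\chi|^2\le C\mu(S).
\]

For two sets we imitate this cut-off. Let $e(z)=\varrho(z)^{-n}\mu(100B_z)$, and call $z$ \emph{good} if $e(z)\le\eps(n)$. Let $z$ be good. If $N$ misses $40B_z$, the density estimates give $E=E'$ in $20B_z$. Otherwise, since $c$ is small, $N\cap100B_z$ is a single almost flat graph. Then $\eps$-regularity and interior elliptic estimates show that, in $20B_z$, the set $E'$ is obtained from $E$ by moving its boundary to the normal graph of a function $u$ with
\begin{equation}\label{eq:good}
 \frac{|u|}{\varrho}+|\nabla u|\le Ce(z)^{1/2}\le\frac c{100}.
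\end{equation}

Choose a maximal disjoint family of balls $B_{z_i}$ centered at points of $Y'$ that are not good. Then $W=\bigcup5B_{z_i}$ contains all such points. The balls $100B_{z_i}$ have bounded overlap, so
\begin{equation}\label{eq:bad}
 \sum_i\varrho(z_i)^n\le C\mu(S).
\end{equation}
Define two sets $F,F'$ as follows.
\begin{itemize}
\item In $W$, let $(F,F')=(E,E')$.
\item Outside $W\cup Y'$, let $(F,F')=(E',E)$ where $\chi=1$, and $(F,F')=(E,E')$ where $\chi=0$.
\item In $Y'\setminus W$, let $F$ and $F'$ be bounded by the graphs of $\chi u$ and $(1-\chi)u$.
\end{itemize}
By \eqref{eq:good} the last two prescriptions match along $\partial Y'\setminus W$. The sets $F\Delta E$ and $F'\Delta E'$ are bounded, and $W\cup Y'\subset S$. Strictness of $E$ and minimality of $E'$ therefore give, in a large ball,
\[
 \kappa\mu(A\setminus S)\le P(F)+P(F')-P(E)-P(E').
\]

We estimate the right side in three parts. Let $G=(N\cap Y)\setminus\bigcup6B_{z_i}$. Over $G$ the four boundaries are the graphs of $\chi u$, $(1-\chi)u$, $0$ and $u$. As $N$ is minimal, the area element of the graph of $w$ is $1+O(|\nabla w|^2+w^2/\varrho^2)$. By \eqref{eq:good} and Fubini's theorem, this part contributes at most
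\[
 C\int_G|\nabla u|^2+\frac{u^2}{\varrho^2}\le C\int_Ge\,d\cH^n\le C\mu(S).
\]
In $\bigcup10B_{z_i}$, each boundary consists of pieces of spheres, of minimizing boundaries and of small graphs. Its area there is at most $C\mu(S)$ by \eqref{eq:bad}. Everywhere else the pair $\{\partial F,\partial F'\}$ coincides with $\{\partial E,\partial E'\}$, and the areas cancel.
\end{proof}

\subsection{Localization}
Let $\Sigma$ be a minimal hypersurface with at least one singular point, so that $\varrho$ is finite, and work in a chart $B_4\subset\RR^{n+1}$. Let $\theta(t)=(1-|t|)_+$, and let $p$ be a large integer. For $i\in\ZZ$ and $m\in\ZZ^{n+1}$, define a \emph{cell} of size $\lambda=\lambda_\omega=e^{pi}$ by
\[
 \omega(z)=\theta\Big(\frac{\log\varrho(z)}p-i\Big)\prod_{l=1}^{n+1}\theta\Big(\frac{z_l}{e^{2p}\lambda}-m_l\Big).
\]
Its enlargement is
\[
 O_\omega=\Big\{z:\ \tfrac14e^{-p}\lambda<\varrho(z)<4e^p\lambda,\quad \Big|\frac{z_l}{e^{2p}\lambda}-m_l\Big|<2\ \text{ for all }l\Big\}.
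\]
Suppose the metric is close to $\gE$. Then $\omega$ and $\omega^\sharp$ are supported in $O_\omega$, and on $\{\varrho>0\}$ we have
\begin{equation}\label{eq:cells}
 \sum_\omega\omega=1,\qquad \sum_\omega\big(\omega^\sharp+\varrho|\nabla\omega|\big)\le\frac{C_n}p,\qquad \sum_\omega\mathbf 1_{O_\omega}\le C_n .
\end{equation}
Let $\tilde\omega=\omega/(\sum\omega^2)^{1/2}$. Fix $p$ so large that
\begin{equation}\label{eq:p}
 \frac{C_0C_n}p\le\frac14,\qquad \sum_\omega|\nabla\tilde\omega|^2\le\frac{\kappa_1}{4\varrho^2}.
\end{equation}

By an \textbf{$\eps$-pair} we mean two singular minimal hypersurfaces $\Sigma,\Sigma'$, for metrics $g,g'$, that are $\eps$-controlled below scale $1$, together with a chart $B_4$ in which both metrics are within $\eps$ of $\gE$ in $C^4$. We choose sets $E,E'$ that they bound in $B_4$, and put $\tau=\|g-g'\|_{C^3(B_2)}$. The cells and the measure $\mu$ are defined using $(g,\Sigma)$.

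\begin{Lem}\label{lem:cell}
There are $\eps_0,\lambda_*,C>0$ such that, for every $\eps_0$-pair and every nonzero cell $\omega$ with $\lambda_\omega\le\lambda_*$, the following hold.
\begin{enumerate}[(i)]
\item If $\supp\omega$ meets $B_3$, then $Q(\varphi,\varphi)\ge\frac12\kappa_1\|\varphi\|^2$ for $\varphi\in C^1_c(\Sigma\cap O_\omega)$.
\item If $\supp\omega$ meets $B_1$, then
\[
 \int\omega\,d\mu\le C_0\int\omega^\sharp\,d\mu+\frac{\mu(O_\omega)}{4C_n}+C\tau^2\lambda_\omega^n .
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose this fails with $\eps_0=\lambda_*=1/j$ and $C=j$. Rescale so that $\lambda_\omega=1$, and center the box of $\omega$ at the origin. Pass to a subsequence. Since $\varrho_j\le e^p$ somewhere in the box, $\Sigma_j$ converges with multiplicity one to a non-flat $\kappa$-strict boundary $N=\partial E$. The hypersurfaces $\Sigma_j'$ either leave every compact set or converge with multiplicity one to a minimizing boundary. In both cases $E_j'\to E'$ with $E'$ minimizing. The functions $\varrho_j,\omega_j,\omega_j^\sharp$ converge locally uniformly.

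On $O_{\omega_j}$ we have $\varrho_j\ge e^{-p}/4$, so the convergence of $\Sigma_j$ is $C^3$ there. Thus (i) holds for large $j$ by \eqref{eq:hardy}.

So (ii) must fail. Then $t_j^2:=\mu_j(O_{\omega_j})$ is positive and bounded, and $\tau_j^2\le t_j^2/j$. If $t_j\to t>0$, then $\mu_j\to\mu$ on $\{\varrho>0\}$, and
\[
 \int\omega\,d\mu\ge C_0\int\omega^\sharp\,d\mu+\frac{t^2}{4C_n}.
\]
This contradicts Lemma \ref{lem:cheeger}. If $t_j\to0$, then $E=E'$ in $O_\omega$. On compact subsets of $O_\omega$, $\Sigma_j'$ is then the graph of a function $u_j$ over $\Sigma_j$ with $\int u_j^2\le Ct_j^2$. By elliptic estimates and $\tau_j=o(t_j)$, a subsequence of $u_j/t_j$ converges to a Jacobi field $u$ on $N\cap O_\omega$. Moreover $t_j^{-2}\mu_j\to\frac12u^2\varrho^{-2}\cH^n\llcorner N$ in $O_\omega$. This contradicts the second part of Lemma \ref{lem:cheeger}.
\end{proof}

From now on $\eps_0=\eps_0(n,\kappa)$ is fixed, and \textbf{controlled} means $\eps_0$-controlled.

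\begin{Prop}\label{prop:cacc}
For every $\eps_0$-pair the following hold.
\begin{enumerate}[(i)]
\item For $\varphi\in C^1_c(\Sigma\cap B_3)$,
\[
 Q(\varphi,\varphi)\ge\frac{\kappa_1}4\|\varphi\|^2-C\int_\Sigma\varphi^2 .
\]
The last term may be dropped if $\varrho\le e^{-p}\lambda_*$ on $\supp\varphi$.
\item For $0<r<R\le1$,
\[
 \int_{(E\Delta E')\cap B_r}\frac d{\varrho^2}\le\frac C{(R-r)^2}\int_{(E\Delta E')\cap B_R}d+C\tau^2 .
\]
\end{enumerate}
\end{Prop}

\begin{proof}
(i) We use the localization formula
\[
 Q(\varphi,\varphi)=\sum_\omega Q(\tilde\omega\varphi,\tilde\omega\varphi)-\int\varphi^2\sum_\omega|\nabla\tilde\omega|^2,
\]
together with $\sum\|\tilde\omega\varphi\|^2\ge\|\varphi\|^2$. Cells with $\lambda_\omega\le\lambda_*$ are handled by Lemma \ref{lem:cell}(i). On the other cells $\varrho\ge e^{-p}\lambda_*$, so $Q(\psi,\psi)\ge\|\psi\|^2-C\int\psi^2$ there. Now apply \eqref{eq:p}.

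(ii) By (i) and the cut-off functions used after \eqref{eq:hardy}, $\int_{\Sigma\cap B_{5/2}}\varrho^{-2}\le C$. A point with $\varrho\le\lambda$ lies within $2\lambda$ of some $y\in\overline\Sigma$ with $\varrho(y)\le2\lambda$. By the monotonicity formula, $\int_{\Sigma\cap B_\lambda(y)}\varrho^{-2}\ge c\lambda^{n-2}$. So, for small $\lambda$, the set $\{\varrho\le\lambda\}\cap B_2$ is covered by $C\lambda^{2-n}$ balls of radius $C\lambda$. It follows that $\mu(B_1)\le\int_{B_1}\varrho^{-1}<\infty$. It also follows that $\sum\lambda_\omega^n\le C$, where the sum is over the nonzero cells that meet $B_1$ and have $\lambda_\omega\le\lambda_*$.

Let $\lambda=c(R-r)$, with $c\le\lambda_*$ so small that $O_\omega\subset B_R$ for all cells that meet $B_r$ and have $\lambda_\omega\le\lambda$. These cells sum to $1$ on $B_r\cap\{0<\varrho\le e^{-p}\lambda\}$. Add up Lemma \ref{lem:cell}(ii) over them, and use \eqref{eq:cells} and \eqref{eq:p}:
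\[
 \mu\big(B_r\cap\{\varrho\le e^{-p}\lambda\}\big)\le\tfrac12\mu(B_R)+C\tau^2 .
\]
On the rest of $B_r$ we have $\varrho^{-2}\le C(R-r)^{-2}$. Hence
\[
 \mu(B_r)\le\tfrac12\mu(B_R)+\frac C{(R-r)^2}\int_{(E\Delta E')\cap B_R}d+C\tau^2
\]
for all $0<r<R\le1$. The first term on the right is removed by the standard iteration lemma \cite[Lemma~6.1]{Gi}.
\end{proof}

\subsection{Linearization}

\begin{Cor}\label{cor:lin}
Consider a sequence of $\eps_0$-pairs for which $(g_j,\Sigma_j,E_j)$ and $(g_j',\Sigma_j',E_j')$ both converge, with multiplicity one, to the same $(g,\Sigma,E)$. Suppose that $t_j\to0$,
\[
 \int_{(E_j\Delta E_j')\cap B_1}d_j\le Ct_j^2,\qquad \frac{g_j'-g_j}{t_j}\to2fg\quad\text{in }C^3(B_2).
\]
Then, along a subsequence, the graph functions of $\Sigma_j'$ over $\Sigma_j$, divided by $t_j$, converge in $C^2_{\rm loc}(\Sigma\cap B_1)$ to a solution of $Lu=n\nabla^\perp f$. This solution lies in $\scB(\Sigma\cap B_r)$ for all $r<1$, and
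\begin{equation}\label{eq:weak}
 t_j^{-2}\,\mathbf 1_{E_j\Delta E_j'}\,d_j\,dz\ \rightharpoonup\ \tfrac12u^2\,\cH^n\llcorner\Sigma
\end{equation}
as Radon measures on $B_1$.
\end{Cor}

\begin{proof}
Away from $\Sing(\Sigma)$, the convergence, the equation and \eqref{eq:weak} follow from elliptic estimates. By Proposition \ref{prop:cacc}(ii), the left side of \eqref{eq:weak} gives mass at most $C(r)\eta^2$ to $B_r\cap\{\varrho_j\le\eta\}$. So \eqref{eq:weak} holds across the singular set. The same proposition and Fatou's lemma give $\int_{\Sigma\cap B_r}u^2\varrho^{-2}<\infty$. To bound $\int|\nabla u|^2$, test the equation with $\chi^2\zeta_\eta^2u$, where $\chi\in C_c^\infty(B_1)$, and let $\eta\to0$.
\end{proof}

The limit in \eqref{eq:weak} does not charge coordinate spheres, since these are strictly convex and $\Sigma$ is minimal. Hence the masses of balls converge, even if their centers move.

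\section{Unstable Modes at a Singular Point}\label{sec:modes}

Fix $\kappa$ and an integer $J\ge1$. A compact set $\Omega\subset\scK_\kappa$ of non-flat cones is \textbf{$J$-gapped} if there is $\gamma\in(0,1)$ such that
\begin{itemize}
\item $\gamma$ is not a root of any cone in $\Omega$;
\item every cone in $\Omega$ has at least $J$ roots below $\gamma$.
\end{itemize}
Fix such $\Omega$ and $\gamma$, and let $\beta=2^{2-2\gamma}>1$.

We call $(g,\Sigma)$ \textbf{$\delta$-conical} in a chart $B_{1/\delta}$ if $\|g-\gE\|_{C^4}\le\delta$ there, $0\in\Sing(\Sigma)$, $\Sigma$ is controlled below scale $1/\delta$, and $\Sigma$ is $\delta$-close to $\Omega$ at $(0,1)$. As $\delta\to0$, such hypersurfaces subconverge with multiplicity one to a rotation of a cone in $\Omega$. For two sets $E,E'$, and for a function $u$ on $\Sigma$, put
\[
 D(r)=r^{-n-2}\int_{(E\Delta E')\cap B_r}d,\qquad D_u(r)=\tfrac12\,r^{-n-2}\int_{\Sigma\cap B_r}u^2 .
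\]
The quantity $D$ is invariant under rescaling. It is bounded by a dimensional constant because $0\in\overline\Sigma$.

\begin{Lem}\label{lem:three}
There is $\delta=\delta(\Omega,\gamma,\kappa)>0$ with the following property. Let $(g,\Sigma)$ and $(g',\Sigma')$ be $\delta$-conical in the same chart, and bound $E$ and $E'$. If
\[
 \|g-g'\|_{C^3(B_2)}\le\delta D(1)^{1/2}\qquad\text{and}\qquad D(1/2)\ge\beta D(1),
\]
then $D(1/4)\ge\beta D(1/2)$.
\end{Lem}

\begin{proof}
Take counterexamples with $\delta=1/j$, and let $t_j^2=D_j(1)$, which is positive. Along a subsequence, $E_j$ and $E_j'$ converge to cones. For two cones $D(r)$ is constant in $r$. Since $D_j(1/2)\ge\beta D_j(1)$ and $\beta>1$, this constant is zero. So the two cones coincide and $t_j\to0$.

Corollary \ref{cor:lin} with $f=0$ gives a Jacobi field $u$ on the limit cone with
\[
 D_u(1)\le1,\qquad D_u(1/2)\ge\beta,\qquad D_u(1/4)\le\beta D_u(1/2).
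\]
By Lemma \ref{lem:cone}(i), $D_u(r)=\sum_ia_ir^{2\gamma_i-2}$ with $a_i\ge0$. Therefore
\begin{align*}
 \sum_ia_i\big(2^{2-2\gamma_i}-\beta\big)^2&=D_u(1/4)-2\beta D_u(1/2)+\beta^2D_u(1)\\
 &\le\beta\big(\beta D_u(1)-D_u(1/2)\big)\le0 .
\end{align*}
As $\gamma$ is not a root, every $a_i$ vanishes. This contradicts $D_u(1/2)\ge\beta$.
\end{proof}

\begin{Lem}\label{lem:fields}
After decreasing $\delta$, the following also holds. If $(g,\Sigma)$ is $\delta$-conical, then $Q(\varphi,\varphi)\ge\frac14\kappa_1\|\varphi\|^2$ for $\varphi\in C^1_c(\Sigma\cap B_4)$. Moreover, there is a $J$-dimensional space of Jacobi fields in $\scB(\Sigma\cap B_4)$ whose nonzero elements satisfy $D_w(1/2)>\beta D_w(1)$.
\end{Lem}

\begin{proof}
We have $\varrho\le5$ in $B_4$. So the first claim is Proposition \ref{prop:cacc}(i), applied after shrinking by the factor $e^{-p}\lambda_*/5$.

For the second claim, suppose it fails along a sequence $\Sigma_j\to\bC$ with $\delta=1/j$. Let $V$ be the span of $|z|^{\gamma_i}\psi_i$, $i\le J$, on $\bC$. Each $v\in V$ satisfies $D_v(1/2)\ge2^{2-2\gamma_J}D_v(1)$, and $2^{2-2\gamma_J}>\beta$. Fix $\eta>0$, and transplant $\zeta_\eta v$ to a function $v_j$ on $\Sigma_j\cap B_5$ by the graphical convergence. On the cone,
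\[
 Q(\zeta_\eta v,\varphi)=\int_\bC v\,\nabla\zeta_\eta\cdot\nabla\varphi-\varphi\,\nabla\zeta_\eta\cdot\nabla v .
\]
Hence, for all $\varphi\in C^1_c(\Sigma_j\cap B_4)$,
\[
 |Q(v_j,\varphi)|\le\big(C\epsilon(\eta)+o(1)\big)\|\varphi\|,
\]
where $\epsilon(\eta)$ is the norm of $v$ on $B_5\cap\{\varrho\le2\eta\}$. Note that $\epsilon(\eta)\to0$ as $\eta\to0$.

By the first claim, there is a unique $y_j$ in the closure of $C^1_c(\Sigma_j\cap B_4)$ such that $w_j=v_j-y_j$ is a Jacobi field in $B_4$. It satisfies $\|y_j\|\le C\epsilon(\eta)+o(1)$. The map $v\mapsto w_j$ is linear. If $\eta$ is small and $j$ is large, the quadratic forms $v\mapsto D_{w_j}(r)$, for $r=1/2$ and $r=1$, are as close as we like to $v\mapsto D_v(r)$. So the image of $V$ is a space of the required kind, a contradiction.
\end{proof}

For each $J$-gapped $\Omega$ we fix a choice of $\gamma$, and a number $\delta(\Omega)\le\eps_0$ for which both lemmas hold.

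\section{Proof of Theorem \ref{thm:main}}

We prove a slightly stronger statement, in which uniqueness of the tangent cone is replaced by a spectral gap.

\begin{Thm}\label{thm:gap}
Let $\ell\ge0$ and $J=n+2+\ell$. For a generic family $\{g_a\}_{a\in[0,1]^\ell}$, no minimal hypersurface with strict blow-ups in any $(M,g_a)$ has a singular point whose set of tangent cones is $J$-gapped.
\end{Thm}

Fix $\kappa$, a $J$-gapped set $\Omega$, $\delta=\delta(\Omega)$ and $\lambda>0$. Let $\scP=\scP(\kappa,\Omega,\lambda)$ be the set of triples $(g,\Sigma,x)$ such that
\begin{itemize}
\item $\Sigma\subset(M,g)$ is a minimal hypersurface controlled below scale $\lambda$;
\item $x\in\Sing(\Sigma)$, and $\Sigma$ is $\delta$-close to $\Omega$ at $(x,r)$ for all $r\le\lambda$.
\end{itemize}
Give $\scP$ the topology of $C^\infty$ convergence of $g$, varifold convergence of $\Sigma$ and convergence of $x$. It is separable and metrizable. The projection $\Pi(g,\Sigma,x)=g$ is proper, by \eqref{eq:proper} and the continuity of $\varrho$.

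Let $(g_0,\Sigma_0,x_0)\in\scP$. Over any fixed compact subset of $\Sigma_0$, every nearby $\Sigma$ is a $g_0$-normal graph. We denote its graph function by $w_\Sigma$.

\begin{Prop}\label{prop:lip}
There are
\begin{itemize}
\item functions $f_1,\dots,f_q\in C^\infty(M)$ with $q\ge J$, for which we write $f_s=\sum s_if_i$;
\item a linear map $\Lambda(s,w)\in\RR^{q-J}$, which depends on $w$ only through finitely many integrals $\int_{\Sigma_0}w\psi$ with $\psi\in C^\infty_c(\Sigma_0)$;
\item a closed neighborhood $\scU$ of $(g_0,\Sigma_0,x_0)$ in $\scP$, and a constant $C$,
\end{itemize}
such that, for all $(g,\Sigma,x),(g',\Sigma',x')\in\scU$ and all $s\in\RR^q$ with $|s|\le1/C$,
\begin{equation}\label{eq:lip}
 |s|\le C\Big(\|g'-e^{2f_s}g\|_{C^3}+\dist(x,x')+|\Lambda(s,w_{\Sigma'}-w_\Sigma)|\Big).
\end{equation}
\end{Prop}

\begin{proof}
Use $g_0$-normal coordinates at $x_0$. Choose $0<\rho<\min\{1,\delta\lambda\}$ so small that $g_0$, dilated by $1/\rho$, is within $\delta/2$ of $\gE$ in $C^4(B_{2/\delta})$. Then every triple $(g,\Sigma,x)\in\scP$ near $(g_0,\Sigma_0,x_0)$ is $\delta$-conical in this chart, after translating $x$ to the origin and dilating by $1/r$, for every $r\le\rho$.\\

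\paragraph{\textbf{Step 1: the unstable modes can be excited from outside}}
By Proposition \ref{prop:cacc}(i) and a partition of unity,
\[
 Q(u,u)\ge c\|u\|^2-C\int u^2\qquad\text{on }\scB(\Sigma_0).
\]
So the kernel $K$ of $L$ in $\scB(\Sigma_0)$ is finite-dimensional. For $h\in L^2(\Sigma_0)$, the equation $Lu=h$ is solvable in $\scB(\Sigma_0)$ if and only if $h\perp K$. Let
\[
 \scD=C_c^\infty(\Sigma_0\setminus\overline{B_{3\rho}}),\qquad V=\{u\in\scB(\Sigma_0):Lu\in\scD\}.
\]

We claim that every Jacobi field $w\in\scB(\Sigma_0\cap B_{4\rho})$ is a limit in $L^2(\Sigma_0\cap B_\rho)$ of elements of $V$. This is the usual duality argument for Runge approximation. Let $\varphi\in L^2(\Sigma_0\cap B_\rho)$ be orthogonal to $V$. Since $K\subset V$, we can solve $Lv=\varphi$. If $h\in\scD$ and $h\perp K$, then $h=Lu$ with $u\in V$, and $\int vh=\int u\varphi=0$. It follows that $v$ agrees outside $\overline{B_{3\rho}}$ with an element of $K$. After subtracting this element, $v$ is supported in $\overline{B_{3\rho}}$. Then $\int\varphi w=-Q(v,w)=0$, which proves the claim.

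By the claim and Lemma \ref{lem:fields}, there is a $J$-dimensional subspace $U\subset V$ with
\begin{equation}\label{eq:U}
 D_u(\rho/2)>\beta D_u(\rho)\qquad\text{for all }u\in U\setminus\{0\}.
\end{equation}

\paragraph{\textbf{Step 2: choice of $f_i$ and $\Lambda$}}
By the first part of Lemma \ref{lem:fields}, no nonzero element of $K$ is supported in $\overline{B_{3\rho}}$. So we can choose $h_1,\dots,h_q\in\scD$ whose span contains $L(U)$ and whose $L^2$-projections span $K$. The space
\[
 \scT=\Big\{(s,u)\in\RR^q\times\scB(\Sigma_0):Lu=\sum s_ih_i\Big\}
\]
has dimension $(q-\dim K)+\dim K=q$. Lift $U$ linearly to a $J$-dimensional subspace $\widehat U\subset\scT$. The coordinates $s_i$ and the integrals $\int u\psi$ separate the points of $\scT$. Hence there is a linear map $\Lambda$ of the stated form whose kernel on $\scT$ is exactly $\widehat U$. Finally, choose $f_i\in C_c^\infty(M\setminus\overline{B_{3\rho}})$, supported in a tubular neighborhood of $\supp h_i$, with $n\nabla^\perp f_i=h_i$ on $\Sigma_0$.\\

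\paragraph{\textbf{Step 3: the estimate}}
Suppose that \eqref{eq:lip} fails for every $\scU$ and $C$. Then there are triples $(g_j,\Sigma_j,x_j)$ and $(g_j',\Sigma_j',x_j')$ in $\scP$ converging to $(g_0,\Sigma_0,x_0)$, and $0\ne s_j\to0$, for which the three terms on the right of \eqref{eq:lip} are $o(|s_j|)$.

Choose diffeomorphisms $\Psi_j$ of $M$ with $\Psi_j(x_j')=x_j$, whose distance from the identity in each $C^k$ is $O(\dist(x_j,x_j'))$. Replace the second triple by its image under $\Psi_j$. It still lies in $\scP$, and the three terms are still $o(|s_j|)$. Thus we may assume that $x_j'=x_j$.

In any small ball, choose the sets $E_j,E_j'$ bounded by $\Sigma_j,\Sigma_j'$ so that they have the same limit. For large $j$ the sets $E_j\Delta E_j'$ from a finite cover patch together to a set $R_j\subset M$. Put
\[
 t_j^2=|s_j|^2+\int_{R_j}d_j ,
\]
so that $t_j\to0$. Along a subsequence $s_j/t_j\to s$, and then $(g_j'-g_j)/t_j\to2f_sg_0$ in $C^3$. Apply Corollary \ref{cor:lin} in finitely many rescaled charts. We obtain $u\in\scB(\Sigma_0)$ with
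\[
 (s,u)\in\scT,\qquad |s|^2+\tfrac12\int_{\Sigma_0}u^2=1,\qquad \Lambda(s,u)=0 .
\]
Hence $(s,u)$ is a nonzero element of $\widehat U$, and $u$ satisfies \eqref{eq:U}.

Let $D_j(r)$ be the quantity $D$ of the two hypersurfaces, for balls centered at $x_j$. By \eqref{eq:weak}, for large $j$,
\[
 D_j(\rho/2)\ge\beta D_j(\rho),\qquad D_j(\rho)\ge ct_j^2,
\]
with $c>0$ independent of $j$. The functions $f_i$ vanish on $B_{2\rho}(x_j)$. So $\|g_j'-g_j\|_{C^3}=o(t_j)$ there, and this norm does not increase under dilation. Fix $j$ so large that it is at most $\delta D_j(\rho)^{1/2}$. Then Lemma \ref{lem:three} applies at the scales $\rho,\rho/2,\rho/4,\dots$ in turn, since $D_j$ increases at each step. It gives
\[
 D_j(2^{-i}\rho)\ge\beta^iD_j(\rho)\longrightarrow\infty\qquad\text{as }i\to\infty .
\]
This is impossible, because $D_j$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
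We first show that countably many sets $\scP$ suffice. We may take $\kappa$ rational. To each $J$-gapped $\Omega\subset\scK_\kappa$ associate the collection of compact sets of cones all of whose elements are strictly less than $\delta(\Omega)$-close to $\Omega$, in the sense of the integral condition defining closeness. This collection is an open neighborhood of $\Omega$ in the Hausdorff topology. By the Lindel\"of property, countably many such neighborhoods, centered at sets $\Omega_i$, cover all $J$-gapped sets. Suppose that $\Sigma\subset(M,g)$ has $\kappa$-strict blow-ups and that its set of tangent cones at a singular point $x$ is $J$-gapped. Then $(g,\Sigma,x)\in\scP(\kappa,\Omega_i,\lambda)$ for some $i$ and some rational $\lambda>0$.

Each $\scP$ is in turn covered by countably many neighborhoods $\scU$ from Proposition \ref{prop:lip}. The set $\Pi(\scU)$ is closed because $\Pi$ is proper. Hence the set of families $\{g_a\}$ that meet $\Pi(\scU)$ is closed. It remains to show that it has empty interior.

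Given a family $\{g_a\}$, let $Z$ be the set of $s\in\RR^q$, $|s|\le1/(2C)$, such that $(e^{2f_s}g_a,\Sigma,x)\in\scU$ for some $a$, $\Sigma$ and $x$. Apply \eqref{eq:lip} to two such triples, with $s'-s$ in place of $s$. Since $\Lambda$ is linear,
\[
 |s'-s|\le C'\big(|a'-a|+\dist(x,x')+|\Lambda(s',w_{\Sigma'})-\Lambda(s,w_\Sigma)|\big).
\]
So $(a,x,\Lambda(s,w_\Sigma))\mapsto s$ is a well-defined Lipschitz map onto $Z$ from a subset of $[0,1]^\ell\times M\times\RR^{q-J}$. This space has dimension $\ell+(n+1)+(q-J)=q-1$. Therefore $Z$ has measure zero in $\RR^q$. For arbitrarily small $s\notin Z$, the family $\{e^{2f_s}g_a\}$ misses $\Pi(\scU)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:families}]
By Allard's theorem the tangent cone at a singular point is not flat. The lower bound for $\Index(\Gamma)$ is then Lemma \ref{lem:cone}(ii). Suppose that $\Index(\Gamma)\ge n+2+\ell$. Choose $\gamma\in(0,1)$ larger than every root of $\bC$ that is less than $1$. All tangent cones at $x$ are rotations of $\bC$, so they form an $(n+2+\ell)$-gapped set. Theorem \ref{thm:gap} excludes this for a generic family, which proves Theorem \ref{thm:families}. For $\ell=0$ the two bounds are incompatible, and this is Theorem \ref{thm:main}.
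\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:HS}]
By Proposition \ref{prop:examples}, a hypersurface of Hardt--Simon type has strict blow-ups. Its tangent cones at a singular point form a connected set contained in finitely many orbits of $O(n+1)$, so they lie in a single orbit. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{Rem}
By Lemma \ref{lem:cone}(ii), every non-flat strict cone has $n+2$ roots below any $\gamma>0$. So Theorem \ref{thm:gap} with $\ell=0$ says more than Theorem \ref{thm:main}. If, for a generic metric, a hypersurface with strict blow-ups had a singular point, then the roots of the tangent cones at that one point would have to fill the whole interval $(0,1)$.
\end{Rem}

\end{document}
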